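\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CS}{\mathcal S}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\PPi}{\boldsymbol{\Pi}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Diagram-free convergence of tree-based models\\ beyond variance blowup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a BPHZ theorem for decorated trees, under a spectral gap inequality, with no lower bound on the degrees of the trees. The renormalised model is bounded as soon as its components of degree below that of white noise are bounded at unit scale, and it then converges exactly when these components do. For every subcritical equation with one kernel, we deduce at the level of models the variance renormalisation predicted by Hairer, including the logarithmic borderline. The limit is the BPHZ model of new white noises, composed with a contraction of trees. The proofs rest on counterterm-free identities which, unlike those of Bruned and Nadeem, hold for all trees.
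\end{abstract}
\tableofcontents

\section{Introduction}

In the theory of regularity structures \cite{Hai14}, a singular stochastic partial differential equation is solved in two steps. One first builds a model, which is a family of recentred and renormalised iterated integrals $\Pi_x\tau$ indexed by decorated trees. The solution is then a continuous function of the model. The algebra behind this programme is developed in \cite{BHZ,BCCH}, and the first general convergence theorem for models was obtained in \cite{CH} through Feynman diagrams.

An inductive proof without diagrams was found in \cite{LOTT} for a quasilinear equation. It bounds the Malliavin derivative $\delta\Pi_x$ and concludes with a spectral gap inequality. Bruned and Nadeem \cite{BN} carried its algebraic part over to decorated trees, with a general convergence theorem as the goal. Their main theorems say that no counterterm appears when a certain increment $\delta\Pi_x-\Pi_y\,d\Gamma_{yx}$ is evaluated at $y$. They assume either that some degrees are positive or that the counterterms have a special form. General convergence theorems under a spectral gap inequality were then proved by Hairer and Steele \cite{HS} and by Bailleul and Hoshino \cite{BH}. Like \cite{CH}, they require
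\begin{equation}\label{eq:old}
\deg\tau>-D/2\quad\text{for every tree $\tau$ with at least two noises,}
\end{equation}
where $D$ is the scaled dimension, so that $-D/2$ is the degree of white noise.

Subcriticality does not imply \eqref{eq:old}. When \eqref{eq:old} fails, a variance may diverge, as for the L\'evy area of fractional Brownian motion with $H\le1/4$ \cite{CQ}. Let $\alpha_v$ be the regularity of the noise at which \eqref{eq:old} starts to fail, and suppose that the equation is subcritical there. Hairer \cite[Sec.~1.2]{Hai25} predicted that a noise of regularity $\alpha_0\le\alpha_v$, mollified at scale $\eps$, should be multiplied by $\eps^{\alpha_v-\alpha_0}$, or by a negative power of $|\log\eps|$ if $\alpha_0=\alpha_v$, and that the limit is driven by white noise. This behaviour has been established for the KPZ equation \cite{Hai25,GT}, for ordinary differential equations \cite{Hai25}, for the two-dimensional generalised parabolic Anderson model \cite{GH} and for a multiplicative heat equation \cite{DG}. It also governs the rate of convergence to the KPZ equation \cite{GHS}. These works treat one equation at a time since, as recalled in \cite{GHS}, the systematic constructions of models all assume \eqref{eq:old}.

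The present paper removes \eqref{eq:old}. Call a noise or a product of branches \emph{low} if its degree is below $-D/2$, and let $\PPi^\eps$ be the BPHZ model before recentring. Theorem~\ref{thm:main} applies to any finite family of trees, including the quasilinear ones, and to non-Gaussian noises with a spectral gap. For noises which are linear in a white noise, it gives
\[
(\Pi^\eps,\Gamma^\eps)\text{ is tight}\iff
\sup_\eps\E|\PPi^\eps\tau(\phi)|^2<\infty\ \text{ for each low $\tau$ and each test function $\phi$}.
\]
In that case the model converges if and only if its low components do. Under \eqref{eq:old} only noises can be low, and one recovers the convergence of mollified models proved in \cite{HS}. Theorem~\ref{thm:var} then proves Hairer's prediction for the models of all equations with one kernel, which is the class considered in \cite{BN}. For Gaussian noise the limit is
\[
\Pi_x=\Pi_x^\eta\,\mathcal C,
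\]
where $\Pi^\eta$ is the BPHZ model of explicit white noises $\eta$ and $\mathcal C$ contracts subtrees of degree $-D/2$. The first model of this kind is the ``pure area'' model of \cite{GH}. For systems with several kernel symbols, we show that the predicted normalisation can fail (Remark~\ref{rem:counter}). Theorem~\ref{thm:main} still applies to them, but we do not compute their limits. All our statements concern models, and we do not discuss the solution map.

Here are the main ideas. The identities of \cite{BN} extend to all trees (Proposition~\ref{prop:diag}), but counterterms then reappear. We therefore localise in scale rather than at a point. Let $W_n\sigma$ be the renormalised integrand of a tree $\sigma$, built from the parts of the kernel and of the noise at scales below $2^{-n}$. Schematically,
\begin{align*}
W_n\sigma-W_{n+1}\sigma&=\sum_{\text{cuts of }\sigma}(\text{smooth factors})\bigotimes W_{n+1}(\text{pieces}),\\
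\Pi_x\tau(\phi)&=\sum_{\sigma\subset\tau}W_n\sigma(\phi\times\text{smooth factors}).
\end{align*}
Neither identity contains a counterterm. The first is a discrete form of the flow equation of Duch \cite{Duch}, whose tree version and link with the BPHZ character are studied in \cite{CF,BM}. The treatment of expectations and Taylor remainders along the flow also comes from \cite{Duch}. The second identity turns bounds on the flow into bounds on the model. In place of the cumulants of \cite{Duch}, we use the single Hilbert norm
\[
\tn{F}^2=\sum_{k\ge0}\frac1{k!}\|\E\,\delta^kF\|_{L^2}^2 .
\]
The spectral gap inequality, iterated as in \cite{AW}, makes it an algebra norm that controls all moments. Below degree $-D/2$, its square behaves along the flow like one more renormalisation constant, and is controlled by its value at unit scale.

The paper is organised as follows. Section~\ref{sec:trees} fixes the notation for trees. Section~\ref{sec:models} gives the assumption on the noise and recalls the recursive BPHZ model. Section~\ref{sec:alg} contains the algebraic identities. In Section~\ref{sec:stoch} we prove the convergence theorem, and in Section~\ref{sec:var} we apply it to variance renormalisation.

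\section{Decorated Trees}\label{sec:trees}

We work on $\R^d$ with a scaling $\mathfrak s$ made of positive integers, and set $D=\sum_i\mathfrak s_i$. For $t>0$, $x\in\R^d$ and $k\in\mathbb N^d$, we write $tx=(t^{\mathfrak s_i}x_i)_i$, $|x|=\max_i|x_i|^{1/\mathfrak s_i}$ and $|k|=\sum_i\mathfrak s_ik_i$. The \emph{order} of $k$ is $\sum_ik_i$.

Decorated trees are defined recursively by
\[
\tau=X^k\,\Xi^l\prod_i\CI_{a_i}(\tau_i),\qquad k,a_i\in\mathbb N^d,\quad l\in\{0,1\}.
\]
We allow finitely many kernel symbols $\CI$ and noise symbols $\Xi$, each with its own degree, and drop their indices. A noise is a terminal edge whose tip is not counted as a node. We denote the root by $o$, the nodes by $N_\tau$, the edges by $E_\tau$ and the node decorations by $\mathfrak n(v)$. An edge $e$ starts at the node $e_-$, and a kernel edge ends at $e_+$. A noise edge has degree $\alpha<0$. An edge $\CI_a$ has degree $\beta-|a|$ with $\beta>0$, and this degree may have either sign. The degree $\deg\tau$ is the sum of the degrees of the edges and of the $|\mathfrak n(v)|$.

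The \emph{shape} of a tree is obtained by erasing its node decorations. For a shape $\sigma$, we write $\sigma^k$ for the tree with decorations $k=(k_v)$, where always $k_o=0$. A \emph{subtree} is a connected subgraph of the shape with at least one node. It may contain a node without containing the noise at that node. A \emph{root subtree} $\sigma$ of $\tau$ is one containing $o$, and $\partial\sigma$ is the set of edges $e\notin E_\sigma$ with $e_-\in N_\sigma$. The \emph{branch} $\tau_e$ consists of $e$ and everything above it. A \emph{bare leaf} is a node other than $o$ at which no edge starts. A \emph{product} is a tree $\sigma^k$ with no bare leaf and at least two edges at the root.

We fix a finite set $\CS$ of shapes which is closed under taking subtrees. The regularity structure is spanned by the set $T_0$ of trees with shape in $\CS$, no bare leaf, and degree below a large fixed bound. As usual, $\CI_a(X^k)$ is identified with $0$ in it. For instance, $\CS$ may consist of the shapes with a bounded number of edges generated by a normal rule \cite{BHZ}, subcritical or not.

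\begin{assumption}\label{ass:generic}
One has $2\deg\sigma\notin\mathbb Z$ for every $\sigma\in\CS$ containing a noise.
\end{assumption}

This can always be arranged by lowering $\alpha$ slightly.

\begin{definition}
A tree is \emph{low} if it is a noise or a product, has its shape in $\CS$, and has degree less than $-D/2$. The finite set of low trees is denoted by $T_{\rm low}$.
\end{definition}

\section{Renormalised Models}\label{sec:models}

The kernel is $K=\sum_{n\ge0}K_n$, as in \cite[Ass.~5.1 and~5.4]{Hai14}. Each $K_n$ is smooth, is supported in $\{|x|\le2^{-n}\}$, satisfies $|\partial^kK_n|\lesssim2^{n(D-\beta+|k|)}$, and annihilates polynomials up to a degree which is large in terms of $T_0$. Implicit constants never depend on $n$ or $\eps$, and we often omit $\eps$ from the notation.

A \emph{polynomial} in a random distribution $\zeta$ is a finite sum $F=\sum_j\zeta^{\otimes j}(f_j)$ with smooth compactly supported $f_j$. Its Malliavin derivative $\delta F=\partial F/\partial\zeta$ is a random element of $L^2$.

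\begin{assumption}\label{ass:noise}
The random distribution $\zeta$ has one component for each noise symbol and may depend on $\eps$. It is centred and stationary, has finite moments, and satisfies
\begin{equation}\label{eq:SG}
\Var F\lesssim\E\|\delta F\|_{L^2}^2
\end{equation}
for all polynomials $F$. The noise is a finite sum $\xi^\eps=\sum_{n\ge0}\xi_n$ with $\xi_n=Q_n^\eps*\zeta$. Each $Q^\eps_n$ is smooth, is supported in $\{|x|\lesssim2^{-n}\}$, converges uniformly as $\eps\to0$, and satisfies, for some $\kappa>0$,
\[
|\partial^kQ_n^\eps|\lesssim2^{n(D/2-\alpha-\kappa+|k|)}.
\]
\end{assumption}

This covers mollifications of a noise with a spectral gap in a Sobolev norm. Fix $\varrho\in C_c^\infty$ with integral one, and let $\varrho^\eps=\eps^{-D}\varrho(\eps^{-1}\cdot)$.

\begin{lemma}\label{lem:moll}
Let $\xi$ be a centred stationary tempered distribution with finite moments such that, for all polynomials,
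\begin{equation}\label{eq:SGxi}
\Var F\lesssim\E\int(1+|\omega|)^{-2\alpha_0-D}\big|\widehat{\partial F/\partial\xi}(\omega)\big|^2d\omega .
\end{equation}
If $\lambda_\eps$ converges and $0\le\lambda_\eps\lesssim1\wedge\eps^{\alpha+\kappa-\alpha_0}$, then $\xi^\eps=\lambda_\eps\varrho^\eps*\xi$ satisfies Assumption~\ref{ass:noise}.
\end{lemma}
\begin{proof}
Let $s=\alpha_0+D/2$. Take an even $\chi\in C_c^\infty$ with $\hat\chi\ne0$ on the unit ball, and let $\psi=\sum_i\partial_i^{2M}\chi$ with $M$ large. Set $Q_0=\chi*\chi$ and $Q_n=2^{n(D-s)}(\psi*\psi)(2^n\cdot)$ for $n\ge1$. Then $Q=\sum Q_n$ is compactly supported and $\hat Q\asymp(1+|\omega|)^{-s}$. Hence $\xi=Q*\zeta$ with $\zeta$ satisfying \eqref{eq:SG}. Choose $N$ with $2^{-N}\asymp\eps$. Put $Q_n^\eps=\lambda_\eps\varrho^\eps*Q_n$ for $n<N$ and $Q_N^\eps=\lambda_\eps\varrho^\eps*\sum_{n\ge N}Q_n$. Then $|\partial^kQ_n^\eps|\lesssim\lambda_\eps2^{n(D/2-\alpha_0+|k|)}$, where for $n=N$ one moves the derivatives in $\psi$ onto $\varrho^\eps$. Finally, $\lambda_\eps2^{-n\alpha_0}\lesssim2^{-n(\alpha+\kappa)}$ for $n\le N$.
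\end{proof}

We use the recursive construction of \cite{Bru18}, which is also that of \cite{BN}. Let $\ell$ be a function on trees with $\ell(\mathbf 1)=1$, which otherwise vanishes outside products of negative degree. Its preparation map is
\begin{equation}\label{eq:R}
R\tau=\sum_\sigma\sum_k\frac{\ell(\sigma^k)}{k!}\prod_{v\in N_\sigma}\mathcal D_{k_v}\Big(X^{\mathfrak n(v)}\prod_{e\in\partial\sigma,\ e_-=v}\tau_e\Big),
\end{equation}
where $\sigma$ runs over the root subtrees of $\tau$ and $\mathcal D_k$ is the abstract derivative. One sets $\Pi_x=\hat\Pi_xR$, where $\hat\Pi_x$ is multiplicative, turns $\mathcal D_k$ into $\partial^k$, and satisfies
\begin{equation}\label{eq:model}
\hat\Pi_xX^k=(\cdot-x)^k,\qquad\hat\Pi_x\Xi=\xi^\eps,\qquad
\hat\Pi_x\CI_a(\tau)=\big(1-\mathrm T_x^{\deg\CI_a(\tau)}\big)(\partial^aK*\Pi_x\tau).
\end{equation}
Here $\mathrm T_x^\gamma f=\sum_{|k|<\gamma}\partial^kf(x)(\cdot-x)^k/k!$. The pre-model $\PPi$ is defined in the same way, with $x=0$ and without $\mathrm T_x$. There are multiplicative maps $\Gamma_{xy}$ with $\Pi_x\Gamma_{xy}=\Pi_y$. They fix $\Xi$, translate $X$, and are such that $\Gamma_{xy}\CI_a(\tau)-\CI_a(\Gamma_{xy}\tau)$ is a polynomial in $X$.

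The BPHZ model $Z^\eps=(\Pi,\Gamma)$ of \cite[Thm~6.18]{BHZ} is obtained by requiring
\begin{equation}\label{eq:BPHZ}
\E(\PPi\sigma^k)(0)=0\qquad\text{whenever }\deg\sigma^k<0 .
\end{equation}
For products, this determines $\ell$ by induction on the number of edges. For the other trees it is automatic, because the noise is centred and $K$ annihilates polynomials. The latter property also makes $\PPi$ vanish on trees with a bare leaf.

Let $\CB^r_{n,x}$ be the set of smooth $\phi$ supported in $\{|y-x|\le2^{-n}\}$ with $|\partial^l\phi|\le2^{n(D+|l|)}$ up to order $r$. The seminorms of a model are the best constants in
\begin{equation}\label{eq:norms}
|\Pi_x\tau(\phi)|\lesssim2^{-n\deg\tau},\qquad\|\Gamma_{xy}\tau\|_\gamma\lesssim|x-y|^{\deg\tau-\gamma},
\end{equation}
for $\tau\in T_0$, $\phi\in\CB^r_{n,x}$ and $x,y$ in a compact set. Here $\|\cdot\|_\gamma$ is the norm of the component of degree $\gamma$. All large $r$ give the same topology \cite[Prop.~3.32]{Hai14}.

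\section{Algebraic identities}\label{sec:alg}

We first show what the main identities of \cite{BN} become when nothing is assumed about the degrees or the form of the counterterms. In that paper, the derivation $D_\Xi$ replaces a noise by a symbol $\Xi_1$ standing for a perturbation $\delta\xi$, and $\mathcal Q_0$ kills the trees containing $\Xi_1$. The model $\hat\Pi^0$ is recentred by giving $\Xi_1$ the degree $\alpha+D/2$. In \cite[Secs.~3 and~4]{BN}, a multiplicative map $\bar\Gamma_{yx}=(\Gamma^{R,0}_{yx}\otimes f_x^{R,0})\hat\Delta_0$ is constructed such that
\[
\delta\hat\Pi_x=\hat\Pi_y^0\,\bar\Gamma_{yx}D_\Xi,\qquad d\Gamma_{yx}=\mathcal Q_0\bar\Gamma_{yx}D_\Xi .
\]
It commutes with $R$, agrees with $\Gamma_{yx}$ on trees without $\Xi_1$, and sends a tree to a combination of its root subtrees with node decorations. Set $F_{xy}=\delta\Pi_x-\Pi_y\,d\Gamma_{yx}$. Call a branch \emph{singular} if it is a noise or a derivative of a noise, or if it has a root subtree of degree at most $-D/2$ which contains a noise.

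\begin{proposition}\label{prop:diag}
Let $R$ be a preparation map commuting with $D_\Xi$ and $\mathcal Q_0$, such as \eqref{eq:R} with $\ell=0$ on trees containing $\Xi_1$. For any tree $\tau$, write $R\tau=\sum_jc_jX^{k_j}\prod_i\tau_{j,i}$, where the $\tau_{j,i}$ are branches. Then
\[
(F_{xy}\tau)(y)=\sum_jc_j(y-x)^{k_j}\sum_{i:\ \tau_{j,i}\ \mathrm{singular}}(F_{xy}\tau_{j,i})(y)\prod_{i'\ne i}(\Pi_x\tau_{j,i'})(y).
\]
\end{proposition}
\begin{proof}
Let $\hat F=\hat\Pi^0_y(1-\mathcal Q_0)\bar\Gamma_{yx}D_\Xi$. The commutation properties give $F_{xy}=\hat FR$, and $F_{xy}=\hat F$ on branches. Since $D_\Xi$ is a derivation and $\hat\Pi_y\Gamma_{yx}=\hat\Pi_x$, one has $\hat FX^k=0$ and $\hat F(\tau\bar\tau)=\hat F\tau\,\hat\Pi_x\bar\tau+\hat\Pi_x\tau\,\hat F\bar\tau$. This gives the formula with a sum over all $i$. On a branch which is not singular, $(1-\mathcal Q_0)\bar\Gamma_{yx}D_\Xi$ produces planted trees containing $\Xi_1$ whose degree, after the gain of $D/2$, is positive. Their images under $\hat\Pi_y^0$ vanish at $y$.
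\end{proof}

\begin{remark}
If only noises are singular, this is the diagonal identity of \cite{BN}, with the term coming from $F_{xy}\Xi=\delta\xi$ that has to be added when a root carries a noise. If the trees in $(R-\mathrm{id})\tau$ have no singular branch at the root, one obtains their quasilinear formula. In general the constants $c_j$ survive.
\end{remark}

We now give identities from which the constants disappear for every tree. Attach a variable $z_v\in\R^d$ to each node of a shape $\sigma$, and set $y=z_o$ and $w_v=z_v-z_o$. For smooth $\Phi(y,w)$, compactly supported in $y$, let
\[
L\sigma(\Phi)=\sum_k\frac{\ell(\sigma^k)}{k!}\int\partial_w^k\Phi(y,0)\,dy .
\]
Set $G_{e,n}=\partial^aK_n(z_{e_-}-z_{e_+})$ for an edge $\CI_a$ and $G_{e,n}=\xi_n(z_{e_-})$ for a noise edge. A subscript ${\ge}n$ or ${<}n$ denotes the corresponding sum over scales. For $B\subset E_\sigma$, let $\sigma\setminus B$ be the set of subtrees left after deleting the edges of $B$.

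\begin{definition}
For $\sigma\in\CS$ and $n\ge0$, we set
\begin{equation}\label{eq:W}
W_n\sigma=\sum_{B\subset E_\sigma}\ \prod_{e\in B}G_{e,\ge n}\bigotimes_{\sigma'\in\sigma\setminus B}L\sigma',
\qquad Y_n\sigma^k(\phi)=W_n\sigma\big(\phi(y)w^k\big).
\end{equation}
We also write $\dot W_n=W_n-W_{n+1}$ and $\dot Y_n=Y_n-Y_{n+1}$.
\end{definition}

In the coordinates $y$ and $z_{e_+}-z_{e_-}$, each term of $W_n\sigma$ is a smooth function times a tensor product of distributions, so it is well defined. The following properties can be read off from \eqref{eq:W}.
\begin{itemize}
\item $W_n\sigma$ is supported where $|w_v|\lesssim2^{-n}$ for all $v$.
\item $W_n\sigma(\Phi)$ is a polynomial in $\zeta$. It only involves $\zeta$ within distance $O(2^{-n})$ of the support of $\Phi$ in $y$.
\item $Y_n\sigma^k$ is a smooth stationary field.
\item For fixed $\eps$, $W_n\sigma$ is deterministic for large $n$. It tends to $L\sigma$ as $n\to\infty$, since $\|K_{\ge n}\|_{L^1}\lesssim2^{-n\beta}$.
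\end{itemize}

\begin{proposition}\label{prop:flow}
For every $\sigma\in\CS$, one has
\begin{equation}\label{eq:flow}
\dot W_n\sigma=\sum_{\emptyset\ne B\subset E_\sigma}\ \prod_{e\in B}G_{e,n}\bigotimes_{\sigma'\in\sigma\setminus B}W_{n+1}\sigma' .
\end{equation}
\end{proposition}
\begin{proof}
Insert $G_{e,\ge n}=G_{e,n}+G_{e,\ge n+1}$ in \eqref{eq:W}, and group the terms according to the set $B$ of edges carrying $G_{e,n}$. The remaining sum factorises over $\sigma\setminus B$, and $B=\emptyset$ gives $W_{n+1}\sigma$.
\end{proof}

To recover the model, we define a linear map on branches by
\[
H_{x,n}\Xi=\xi_{<n},\qquad H_{x,n}\CI_a(\tau)=\Pi_x\CI_a(\tau)-\partial^aK_{\ge n}*\Pi_x\tau .
\]

\begin{proposition}\label{prop:ident}
For every tree $\tau$ with shape in $\CS$ and every $n\ge0$, one has
\begin{equation}\label{eq:ident}
\Pi_x\tau(\phi)=\sum_\sigma W_n\sigma\Big(\phi(z_o)\prod_{v\in N_\sigma}(z_v-x)^{\mathfrak n(v)}\prod_{e\in\partial\sigma}(H_{x,n}\tau_e)(z_{e_-})\Big),
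\end{equation}
where $\sigma$ runs over the root subtrees of $\tau$. Moreover, $\PPi\sigma^k(\phi)=W_0\sigma(\phi(z_o)z^k)$.
\end{proposition}
\begin{proof}
By \eqref{eq:R} and \eqref{eq:model}, the identity holds with $L$ in place of $W_n$ and $\Pi_x$ in place of $H_{x,n}$. Call $\sigma_0$ the root subtree in that sum. For each $e\in\partial\sigma_0$, write $\Pi_x\tau_e$ as $H_{x,n}\tau_e+\xi_{\ge n}$ if $\tau_e=\Xi$, and as $H_{x,n}\tau_e+\partial^aK_{\ge n}*\Pi_x\tau'$ if $\tau_e=\CI_a(\tau')$. Expand the product and apply \eqref{eq:ident} to each $\tau'$, by induction on the number of edges. By \eqref{eq:W}, the resulting terms are indexed by a root subtree $\sigma$ of $\tau$ and a set $B\subset E_\sigma$ such that $\sigma_0$ is the root component of $\sigma\setminus B$. Summing over $\sigma_0$ gives \eqref{eq:ident}. The same proof applies to $\PPi$, for which the analogue of $H_{x,0}$ is zero.
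\end{proof}

In particular, $Y_0\sigma^k(\phi)$ is a finite combination of terms $\PPi\sigma^{k'}(\phi')$ with $k'\le k$, and \eqref{eq:BPHZ} reads
\begin{equation}\label{eq:mean}
\E Y_0\sigma^k=0\qquad\text{whenever }\deg\sigma^k<0 .
\end{equation}

\section{Stochastic estimates}\label{sec:stoch}

This section turns the last two propositions into a convergence theorem. For polynomials $F,G$ in $\zeta$, define
\[
\CE(F,G)=\sum_{k\ge1}\frac1{k!}\langle\E\,\delta^kF,\E\,\delta^kG\rangle_{L^2},\qquad
\tn F^2=(\E F)^2+\CE(F),
\]
where $\CE(F)=\CE(F,F)$. The form $\CE$ is translation invariant. It is also \emph{local}: $\CE(F,G)=0$ if $F$ and $G$ involve $\zeta$ on disjoint sets. If $\zeta$ is a standard white noise, the chaos kernels of $F$ are $\E\delta^kF/k!$, so that $\tn F^2=\E F^2$.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:generic} and~\ref{ass:noise} hold, and suppose that
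\begin{equation}\label{eq:crit}
\sup_\eps\tn{\PPi^\eps\tau(\phi)}<\infty\qquad\text{for each $\tau\in T_{\rm low}$ and each $\phi\in C_c^\infty$.}
\end{equation}
\begin{enumerate}
\item[(i)] The BPHZ models $Z^\eps$ are tight, and their seminorms are bounded in every $L^p$, $p<\infty$.
\item[(ii)] The pair $(\zeta,Z^\eps)$ converges in law if and only if the finite-dimensional distributions of $(\zeta,(\PPi^\eps\tau)_{\tau\in T_{\rm low}})$ converge. If these fields converge in probability against each test function, then $Z^\eps$ converges in every $L^p$.
\end{enumerate}
Conversely, if $\zeta$ is a standard white noise and the $Z^\eps$ are tight, then \eqref{eq:crit} holds.
\end{theorem}

\begin{remark}
Under \eqref{eq:old}, only noises can be low. Lemma~\ref{lem:moll} with $\lambda_\eps=1$ and $\alpha<\alpha_0$ then gives the convergence of the mollified models, as in \cite{HS,BH}. The proof below only uses \eqref{eq:SG} on regions of bounded diameter. The constant in \eqref{eq:SG} may thus depend on the diameter, which allows for periodic $\zeta$.
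\end{remark}

The proof needs some preparation. We begin with the norm.

\begin{lemma}\label{lem:norm}
For polynomials of bounded degree and $p<\infty$, one has
\[
\big(\E\|\delta^kF\|_{L^2}^p\big)^{1/p}\lesssim\tn F\quad(k\ge0),\qquad\tn{FG}\lesssim\tn F\,\tn G .
\]
\end{lemma}
\begin{proof}
Let $U=\delta^kF$. Applying \eqref{eq:SG} to its coordinates in an orthonormal basis gives $\E\|U\|^2\lesssim\|\E U\|^2+\E\|\delta U\|^2$. For $p=4,8,16,\dots$, applying \eqref{eq:SG} to the polynomial $\|U\|^{p/2}$ gives
\[
\E\|U\|^p\lesssim\big(\E\|U\|^{p/2}\big)^2+\E\big[\|U\|^{p-2}\|\delta U\|^2\big].
\]
By Young's inequality and induction on $p$, $\E\|U\|^p\lesssim\|\E U\|^p+\E\|\delta U\|^p$. The first claim follows by downward induction on $k$. The second follows from the first by the Leibniz rule and the Cauchy--Schwarz inequality.
\end{proof}

We will use two facts from calculus. In both, $C$ is any fixed constant.

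\smallskip\noindent\textbf{(F)} Let $\Theta(z_1,\dots,z_q)$ be supported where all $|z_i-x|\le C2^{-n}$, with $|\partial^l\Theta|\le2^{n|l|}$ up to order $r_1+\dots+r_q+qd+1$. Expanding it in a Fourier series on a larger box and multiplying by cut-offs gives
\[
\Theta=\sum_{\mu\in\mathbb Z^{qd}}c_\mu\,\theta_{\mu,1}\otimes\dots\otimes\theta_{\mu,q},\qquad|c_\mu|\lesssim(1+\|\mu\|)^{-qd-1}.
\]
The $\theta_{\mu,i}$ do not depend on $\Theta$, are supported within $O(2^{-n})$ of $x$, and satisfy $|\partial^l\theta_{\mu,i}|\le2^{n|l|}$ up to order $r_i$.

\smallskip\noindent\textbf{(T)} Let $\Theta(y,w)$ satisfy $|\partial^l\Theta|\le2^{n|l|}$ up to order $r+m$. Let $\Theta^{(m)}$ be $\Theta$ minus the terms $w^k$, $|k|<m$, of its Taylor expansion at $w=0$. For $j\ge n$ and $|w|\le C2^{-j}$, Taylor's formula gives $|\partial^l\Theta^{(m)}|\lesssim2^{-m(j-n)}2^{j|l|}$ up to order $r$.

\smallskip
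We use the notation $\CB^r_{n,x}$ also for functions $\Phi(y,w)$, with the support condition imposed on $y$ only. We write $U_n=O(2^{-n\gamma})$ if there is an $r$ such that $\tn{U_n(\Phi)}\lesssim2^{-n\gamma}$, uniformly in $x$ and $\Phi\in\CB^r_{n,x}$. By a partition of unity, such a bound extends to supports of radius $C2^{-n}$.

The next lemma is the step which replaces \eqref{eq:old}.

\begin{lemma}\label{lem:key}
Let $Y_n=Y_n\sigma^k$, where $\sigma$ contains a noise and $\gamma=\deg\sigma^k<0$. Suppose that $\dot Y_n=O(2^{-n\gamma})$. If $\gamma<-D/2$, suppose also that $\sup_\eps\tn{Y_0(\phi)}<\infty$ for each $\phi$. Then $Y_n=O(2^{-n\gamma})$.
\end{lemma}
\begin{proof}
By stationarity and \eqref{eq:mean}, $|\E Y_n|\le\sum_{j<n}|\E\dot Y_j|\lesssim2^{-n\gamma}$. It remains to bound $\CE$. Let $\nu=2\gamma+D$, which is not an integer, and let $m$ be the least non-negative integer greater than $-\nu$. Let $r_0$ be the order in the bound on $\dot Y_n$, and set $r=r_0+2d+1+m$. For each $\eps$, the quantity
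\[
V=\sup_n\ \sup_{\phi\in\CB^r_{n,0}}2^{n\gamma}\,\CE(Y_n(\phi))^{1/2}
\]
is finite, because $Y_n$ is smooth and is deterministic for large $n$. We bound it uniformly in $\eps$.

The function $c_n(u)=\CE(Y_n(0),Y_n(u))$ is supported in $|u|\lesssim2^{-n}$ by locality, and vanishes for large $n$. With $\dot c_j=c_j-c_{j+1}$, translation invariance gives
\[
\dot c_j(\Theta)=\iint\varrho^{2^{-j}}(y)\,\Theta(y'-y)\Big[\CE\big(\dot Y_j(y),Y_j(y')\big)+\CE\big(Y_{j+1}(y),\dot Y_j(y')\big)\Big]dy\,dy' .
\]
Suppose that $|\partial^l\Theta|\le2^{j|l|}$ on $|u|\lesssim2^{-j}$, up to order $r+r_0+2d+1$. Insert a cut-off and apply (F), with order $r_0$ in the variable of $\dot Y_j$ and order $r$ in the other. The Cauchy--Schwarz inequality for $\CE$ yields
\begin{equation}\label{eq:dotc}
|\dot c_j(\Theta)|\lesssim2^{jD}\cdot2^{-j(D+\gamma)}\cdot V2^{-j(D+\gamma)}=V2^{-j\nu}.
\end{equation}

Consider the moments $c_n(u^l)$ with $|l|<m$, which only occur if $\gamma<-D/2$. Writing $c_0(u^l)$ as a double integral as above and expanding $(y'-y)^l$ gives a finite sum of terms $\CE(Y_0(\psi),Y_0(\psi'))$ with fixed $\psi,\psi'$. So $c_0(u^l)$ is bounded by hypothesis. Since $\nu+|l|<0$, \eqref{eq:dotc} gives
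\[
|c_n(u^l)|\le|c_0(u^l)|+\sum_{j<n}|\dot c_j(u^l)|\lesssim(1+V)2^{-n(\nu+|l|)}.
\]

Now let $\phi\in\CB^r_{n,0}$ and $\Psi(u)=\int\phi(y)\phi(y+u)dy$. Then $|\partial^l\Psi|\lesssim2^{n(D+|l|)}$ up to order $2r=(r+r_0+2d+1)+m$. By (T) and \eqref{eq:dotc},
\begin{align*}
\CE(Y_n(\phi))=c_n(\Psi)&=\sum_{|l|<m}\frac{\partial^l\Psi(0)}{l!}c_n(u^l)+\sum_{j\ge n}\dot c_j(\Psi^{(m)})\\
&\lesssim(1+V)2^{n(D-\nu)}+V2^{nD}\sum_{j\ge n}2^{-m(j-n)}2^{-j\nu}\lesssim(1+V)2^{-2n\gamma},
\end{align*}
because $m+\nu>0$. Hence $V^2\lesssim1+V$, and $V\lesssim1$.
\end{proof}

\begin{proposition}\label{prop:W}
Under \eqref{eq:crit}, one has $W_n\sigma=O(2^{-n\deg\sigma})$ for every $\sigma\in\CS$.
\end{proposition}
\begin{proof}
If $\sigma$ has no noise, then $W_n\sigma=\prod_eG_{e,\ge n}$. The bound follows by moving the derivatives onto the test function and using $\|K_{\ge n}\|_{L^1}\lesssim2^{-n\beta}$. For the other shapes we use induction on the number of edges.

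We first show that
\begin{equation}\label{eq:dotW}
\dot W_n\sigma=O(2^{-n\deg\sigma}).
\end{equation}
Test a term of \eqref{eq:flow} against $\Phi\in\CB^r_{n,x}$, and write $\xi_n=Q_n^\eps*\zeta$. We obtain a tensor product of the $W_{n+1}\sigma'$ and of one copy of $\zeta$ for each noise edge in $B$. It is tested against a function which is smooth at scale $2^{-n}$ and has size
\[
2^{nD}\prod_{e\in B\text{ kernel}}2^{n(D-\deg e)}\prod_{e\in B\text{ noise}}2^{n(D/2-\deg e)} .
\]
Since $\sigma$ is connected, all variables can be cut off at distance $O(2^{-n})$ from $x$. Apply (F) and Lemma~\ref{lem:norm}. Each copy of $\zeta$ contributes $2^{-nD/2}$, and each $\sigma'$ contributes $2^{-n(D+\deg\sigma')}$ by induction. The number of components is one more than the number of kernel edges in $B$, so the powers of $2^{nD}$ cancel. This proves \eqref{eq:dotW}, and hence $\dot Y_n\sigma^k=O(2^{-n\deg\sigma^k})$.

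Next, let $\deg\sigma^k<-D/2$ and $k'\le k$. We claim that $\tn{\PPi\sigma^{k'}(\phi)}$ is bounded in $\eps$. If $\sigma$ has a bare leaf, it vanishes. If $\sigma$ is a noise or a product, this is \eqref{eq:crit}. If $\sigma=\CI_a(\sigma')$, then $\PPi\sigma^{k'}(\phi)$ is $W_0\sigma'$ tested against a fixed function, and the induction applies. So Lemma~\ref{lem:key} gives $Y_n\sigma^k=O(2^{-n\deg\sigma^k})$ whenever $\deg\sigma^k<0$.

Finally, let $m$ be the least non-negative integer greater than $-\deg\sigma$, and let $\Phi\in\CB^r_{n,x}$ with $r$ large. With $\phi_k=\partial_w^k\Phi(\cdot,0)/k!$, we have
\begin{equation}\label{eq:taylor}
W_n\sigma(\Phi)=\sum_{|k|<m}Y_n\sigma^k(\phi_k)+W_n\sigma(\Phi^{(m)}).
\end{equation}
The sum has norm $\lesssim2^{-n\deg\sigma}$ by the previous step. Since $L\sigma(\Phi^{(m)})=0$, the last term equals $\sum_{j\ge n}\dot W_j\sigma(\Phi^{(m)})$. Use (T) and a partition of unity in $y$. On the support of $\dot W_j\sigma$, they split $\Phi^{(m)}$ into $O(2^{(j-n)D})$ test functions at scale $2^{-j}$, each with a coefficient $O(2^{-(j-n)(D+m)})$. By \eqref{eq:dotW}, the last term has norm $\lesssim\sum_{j\ge n}2^{-m(j-n)}2^{-j\deg\sigma}\lesssim2^{-n\deg\sigma}$.
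\end{proof}

The passage from $W$ to the model is deterministic. Fix a large $r$. For a compact set $\mathfrak K$, let $\|W\|_{\mathfrak K}$ be the best constant in
\begin{equation}\label{eq:pathW}
|W_n\sigma(\Phi)|\lesssim2^{-n\deg\sigma},\qquad|\partial^l\xi_n(x)|\lesssim2^{-n(\alpha-|l|)},
\end{equation}
over $n\ge0$, $x\in\mathfrak K$, $\sigma\in\CS$, $\Phi\in\CB^r_{n,x}$ and $l$ of order at most $r$.

\begin{proposition}\label{prop:path}
The seminorms of $Z^\eps$ on a compact set are bounded by a polynomial in $\|W\|_{\mathfrak K}$ for a larger compact set $\mathfrak K$. The map $(W,(\xi_n))\mapsto Z^\eps$ is Lipschitz on bounded sets, also between realisations with different $\eps$.
\end{proposition}
\begin{proof}
We prove the first bound of \eqref{eq:norms} by induction on the number of edges, for test functions supported in a ball of radius $C2^{-n}$ with any fixed $C$. By \eqref{eq:ident}, it suffices to show that every branch satisfies
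\begin{equation}\label{eq:H}
|\partial^lH_{x,n}\tau_e(y)|\lesssim2^{-n(\gamma-|l|)},\qquad\gamma=\deg\tau_e,\quad|y-x|\lesssim2^{-n},
\end{equation}
up to order $r$. For a noise, this follows from $\alpha<0$. For $\tau_e=\CI_a(\tau')$, set $f_j=\partial^aK_j*\Pi_x\tau'$. By induction, $|\partial^lf_j(y)|\lesssim2^{-j(\gamma-|l|)}$ for all $l$ and $|y-x|\lesssim2^{-j}$. Moreover,
\[
H_{x,n}\tau_e=\sum_{j<n}(1-\mathrm T_x^\gamma)f_j-\sum_{j\ge n}\mathrm T_x^\gamma f_j .
\]
Recall that $\gamma\notin\mathbb Z$, and let $m$ be the least non-negative integer greater than $\gamma$. By (T), the derivative $\partial^l$ of the first sum is bounded by $\sum_{j<n}2^{-j\gamma}2^{-m(n-j)}2^{n|l|}$. That of the second is bounded by $\sum_{j\ge n}\sum_{|k|<\gamma}2^{-j(\gamma-|k|)}2^{-n(|k|-|l|)}$. Both give \eqref{eq:H}.

By multiplicativity and induction, the bound on $\Gamma_{xy}$ reduces to a bound on the polynomial $P=\Gamma_{xy}\CI_a(\tau')-\CI_a(\Gamma_{xy}\tau')$. Since $\Pi_x\Gamma_{xy}=\Pi_y$, one has
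\[
\Pi_xP=H_{y,n}\CI_a(\tau')-H_{x,n}\CI_a(\Gamma_{xy}\tau').
\]
Choose $2^{-n}\asymp|x-y|$. Then \eqref{eq:H} and the bound on $\Gamma_{xy}\tau'$ give $|\partial^l\Pi_xP(x)|\lesssim|x-y|^{\gamma-|l|}$, as required. All these formulae are multilinear and do not contain $\ell$, so the same estimates apply to differences.
\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Shrink $\kappa$ so that no $2\deg\sigma$, for $\sigma$ containing a noise, meets an integer as $\alpha$ is raised to $\alpha+\kappa$. Raising $\alpha$ then changes neither $\ell$ nor $T_{\rm low}$, and the proof of Proposition~\ref{prop:W} did not use $\kappa>0$. Hence $W_n\sigma=O(2^{-n(\deg\sigma+\kappa)})$ whenever $\sigma$ contains a noise. The other $W_n\sigma$ are deterministic and independent of $\eps$.

By (F) and Lemma~\ref{lem:norm}, the same bound holds for the $L^p$ norm of $\sup_{\Phi\in\CB^r_{n,x}}|W_n\sigma(\Phi)|$, after increasing $r$. The same argument applies to $\xi_n$. Covering $\mathfrak K$ by $O(2^{nD})$ balls shows that the best constant in \eqref{eq:pathW} at level $n$, over the random terms, is $O(2^{-n(\kappa-D/p)})$ in $L^p$. This is summable for large $p$. It bounds the moments of $\|W\|_{\mathfrak K}$ and, after increasing $r$ once more, gives tightness by the Arzel\`a--Ascoli theorem. Proposition~\ref{prop:path} transfers both properties to $Z^\eps$.

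(ii) The pre-model is a continuous function of the model, through the formula $\PPi=\Pi_0F_0^{-1}$ of \cite[Sec.~8]{Hai14}. This gives the ``only if'' part. For the rest, by tightness and Proposition~\ref{prop:path}, it suffices to prove the joint convergence of the variables $\zeta(\phi)$, $\xi_n(x)$ and $W_n\sigma(\Phi)$.

Call a family $(F^\eps)$ \emph{determined} if, for every $p$, it can be approximated arbitrarily well for $\limsup_{\eps\to0}\|\cdot\|_{L^p}$ by fixed polynomials in finitely many variables $\zeta(\phi)$ and $\PPi^\eps\tau(\phi)$, $\tau\in T_{\rm low}$. Determined families form an algebra which is closed under such approximation. They converge jointly, in law or in probability according to the hypothesis, and their expectations converge. The $\xi_n(x)$ are determined because $Q^\eps_n$ converges.

We show by induction that each $W_n\sigma(\Phi)$ is determined. We may assume that $\sigma$ contains a noise. The expansion used for \eqref{eq:dotW} shows that $\dot W_j\sigma(\Phi)$ is determined. For $J>n$, we apply \eqref{eq:taylor} at level $J$ and use \eqref{eq:mean}. This gives
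\begin{equation}\label{eq:det}
\begin{aligned}
W_n\sigma(\Phi)={}&\sum_{n\le j<J}\dot W_j\sigma(\Phi)+\sum_{\deg\sigma^k<-D/2}\Big(Y_0-\sum_{j<J}\dot Y_j\Big)\sigma^k(\phi_k)\\
&-\sum_{-D/2<\deg\sigma^k<0}\ \sum_{j<J}\E\dot Y_j\sigma^k(\phi_k)+\mathrm{err}_J,
\end{aligned}
\end{equation}
where
\[
\mathrm{err}_J=W_J\sigma(\Phi^{(m)})+\sum_{-D/2<\deg\sigma^k<0}(Y_J-\E Y_J)\sigma^k(\phi_k).
\]
All terms on the right of \eqref{eq:det} other than $\mathrm{err}_J$ are determined. By (T) and Proposition~\ref{prop:W}, $\tn{W_J\sigma(\Phi^{(m)})}\lesssim2^{-J(\deg\sigma+m)}$. Splitting $\phi_k$ into $O(2^{JD})$ pieces at scale $2^{-J}$ and using locality gives
\[
\CE\big(Y_J\sigma^k(\phi_k)\big)\lesssim2^{JD}2^{-2J(D+\deg\sigma^k)}=2^{-J(D+2\deg\sigma^k)}.
\]
Thus $\sup_\eps\tn{\mathrm{err}_J}\to0$ as $J\to\infty$, and $W_n\sigma(\Phi)$ is determined.

For the converse statement, tightness of $Z^\eps$ implies tightness of $\PPi^\eps\tau(\phi)$. For white noise, $\tn\cdot$ is the $L^2$ norm, and it controls the $L^4$ norm by Lemma~\ref{lem:norm}. The Paley--Zygmund inequality then gives \eqref{eq:crit}.
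\end{proof}

\section{Variance renormalisation}\label{sec:var}

We now check \eqref{eq:crit} and compute the limit when \eqref{eq:old} fails. In this section all noise symbols have the same degree $\alpha$. Let $\alpha_v$ be the least value of $\alpha$ for which all products in $\CS$ have degree at least $-D/2$, and let $\deg_v$ be the degree computed with this value. A product $\tau\in\CS$ is \emph{critical} if $\deg_v\tau=-D/2$. We denote by $m_*$ the least number of noises in a critical tree.

\begin{assumption}\label{ass:rule}
One has $\alpha_v<-D/2$. Moreover, if the part of a shape in $\CS$ above a kernel edge contains a noise, then replacing that part by a single noise gives a shape in $\CS$.
\end{assumption}

Consider an equation $u=K*(F(u,\nabla u,\dots)\xi+G(u,\nabla u,\dots))$, possibly vector-valued, with one kernel symbol. The second condition then holds by construction. The first holds if the equation is subcritical at $\alpha_v$, which is the hypothesis of Hairer's prediction. Indeed, if $\alpha_v\ge-D/2$, repeatedly substituting a critical tree for a terminal noise produces infinitely many trees of bounded degree. Assumption~\ref{ass:rule} also holds for the quasilinear rule of \cite{BN}, for which $D=3$ and $\alpha_v=-7/4$.

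\begin{lemma}\label{lem:wick}
Under Assumption~\ref{ass:rule}, each branch at the root of a critical tree is a chain of kernel edges, possibly empty, followed by a noise. If there are at least three such branches, each has $\deg_v\le0$. This inequality is strict for the heat kernel.
\end{lemma}
\begin{proof}
Suppose that two edges start at a node other than the root. The part above this node is a product, so its degree is at least $-D/2>\alpha_v$. Replacing it by a noise gives a product with $\deg_v<-D/2$, a contradiction. If there are at least three branches, deleting one of positive degree gives the same contradiction. For the heat kernel, $\beta=2$ and $D\ge3$. A branch of degree zero would force $\alpha_v\in\mathbb Z$, then $D/2\in\mathbb Z$, and so $\alpha_v\le-3$. Replacing this branch $\CI_a(\cdot)$ by $\CI_a(\Xi)$ would again lower the degree.
\end{proof}

Let $\xi$ be as in Lemma~\ref{lem:moll} with $\alpha_0\le\alpha_v$, and set
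\begin{equation}\label{eq:lambda}
\xi^\eps=\lambda_\eps\,\varrho^\eps*\xi,\qquad
\lambda_\eps=\begin{cases}\eps^{\alpha_v-\alpha_0}&\text{if }\alpha_0<\alpha_v,\\|\log\eps|^{-1/(2m_*)}&\text{if }\alpha_0=\alpha_v,\end{cases}
\end{equation}
for $\eps\le1/2$. We speak of the \emph{Gaussian case} when the following holds. The components of $\xi$ are independent Gaussian fields with a spectral density $S\lesssim(1+|\omega|)^{-2\alpha_0-D}$, which implies \eqref{eq:SGxi}. Moreover, the limits
\[
S^h(\omega)=\lim_{t\to\infty}t^{2\alpha_0+D}S(t\omega),\qquad\hat K^h(\omega)=\lim_{t\to\infty}t^\beta\hat K(t\omega)
\]
exist locally uniformly, and are continuous, on $\omega\ne0$.

Let $\tau=\tau_1\cdots\tau_m$ be critical. Let $M_i(\omega)$ be the product of the multipliers $(\mathrm i\omega)^a\hat K(\omega)$ along the branch $\tau_i$, times the basis vector which labels its noise. Set
\[
M_\tau(\omega_1,\dots,\omega_m)=\frac1{\sqrt{m!}}\sum_{\pi\in\mathfrak S_m}\bigotimes_{i=1}^mM_{\pi(i)}(\omega_i),
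\]
and define $M_\tau^h$ in the same way from $\hat K^h$. For critical trees $\tau,\tau'$ which both have $m$ noises, let
\begin{equation}\label{eq:Sigma}
\Sigma_{\tau\tau'}=\int_{\omega_1+\dots+\omega_m=0}g\,\langle M^h_\tau,M^h_{\tau'}\rangle\prod_{i=1}^mS^h(\omega_i)\prod_{i<m}\frac{d\omega_i}{(2\pi)^d}.
\end{equation}
Here $g=\prod_i|\hat\varrho(\omega_i)|^2$ if $\alpha_0<\alpha_v$, and $g=\mathbf 1_{m=m_*}\mathbf 1_{1\le\max_i|\omega_i|<\mathrm e}$ if $\alpha_0=\alpha_v$. If the numbers of noises differ, set $\Sigma_{\tau\tau'}=0$.

A \emph{cover} $\mathfrak c$ of a tree $\tau$ is a family of node-disjoint critical subtrees which together contain all the noises of $\tau$. The tree $\tau/\mathfrak c$ is obtained by collapsing each $\sigma\in\mathfrak c$ to one node, adding up its node decorations, and giving it a new noise $\Xi_\sigma$ of degree $\deg\sigma$. We set $\mathcal C\tau=\sum_{\mathfrak c}\tau/\mathfrak c$. This map preserves degrees.

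\begin{theorem}\label{thm:var}
Let Assumption~\ref{ass:rule} hold, let $\xi^\eps$ be given by \eqref{eq:lambda}, and let $\alpha<\alpha_v$ be close enough to $\alpha_v$. If $\alpha_0=\alpha_v$, suppose that the inequality in Lemma~\ref{lem:wick} is strict, as it is for the heat kernel. Then the BPHZ models $Z^\eps$ are tight and bounded in every $L^p$.

In the Gaussian case, $(\xi,Z^\eps)$ converges in law, and the limiting model is given by
\[
\Pi_x=\Pi_x^\eta\,\mathcal C .
\]
Here $\eta=(\eta_\tau)_{\tau\ \mathrm{critical}}$ is a white noise with covariance matrix $\Sigma$, independent of $\xi$, and $\Pi^\eta$ is its BPHZ model.
\end{theorem}

\begin{proof}
Let $\theta=\alpha_v-\alpha_0$. For $\alpha$ close to $\alpha_v$, Assumption~\ref{ass:generic} holds, and $T_{\rm low}$ consists of the noises and the critical trees. Lemma~\ref{lem:moll} applies with $\kappa=\alpha_v-\alpha$. Each $Q_n^\eps$ tends to $0$, and $\tn{\xi^\eps(\phi)}\lesssim\lambda_\eps\to0$.

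\smallskip\noindent\emph{Step 1: second moments.}
Let $\tau=\tau_1\cdots\tau_m$ be critical, and set $\tau_I=\prod_{i\in I}\tau_i$. By Lemma~\ref{lem:wick} and \eqref{eq:R},
\[
\PPi\tau_I=\sum_{I'\subset I}\ell(\tau_{I'})\prod_{i\in I\setminus I'}\PPi\tau_i,\qquad\text{so}\qquad
\delta\PPi\tau_I=\sum_{i\in I}\PPi\tau_{I\setminus\{i\}}\,\delta\PPi\tau_i .
\]
Each $\delta\PPi\tau_i$ is deterministic. Also, $\E\PPi\tau_I=0$ for $I\ne\emptyset$, since $\deg\tau_I<0$ when $|I|\ge2$. Hence $\E\delta^k\PPi\tau=0$ for $k<m$. In the Gaussian case, $\PPi\tau$ is therefore the Wick product of the $\PPi\tau_i$. Trees with different $m$ are uncorrelated, and otherwise the cross spectral density is
\[
S^\eps_{\tau\tau'}(\omega)=\lambda_\eps^{2m}\int_{\omega_1+\dots+\omega_m=\omega}\langle M_\tau,M_{\tau'}\rangle\prod_{i=1}^mS(\omega_i)|\hat\varrho(\eps\omega_i)|^2\prod_{i<m}\frac{d\omega_i}{(2\pi)^d}.
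\]
For general $\xi$, one has $\tn{\PPi\tau(\phi)}^2=(2\pi)^{-d}\int|\hat\phi|^2S^\eps_{\tau\tau}$ with $S$ replaced by $\hat Q^2$, which satisfies the same upper bound.

Apart from the mollifiers, the integrand is a finite sum of terms bounded by $\prod_i(1+|\omega_i|)^{-D-b_i}$. Here $b_i+2\theta$ is the sum of $\deg_v$ over one branch of $\tau$ and one branch of $\tau'$. Thus $\sum_ib_i=-D-2m\theta$, and every $b_i$ is negative if $m\ge3$.

Consider a shell $t\le\max_i|\omega_i|<\mathrm et$ with $t\ge2(1+|\omega|)$. If $m=2$, both variables have size comparable to $t$. If $m\ge3$, we integrate over all variables but the largest, and $|\omega_i|^{-D-b_i}$ is locally integrable. In both cases the shell contributes at most a constant times $\lambda_\eps^{2m}t^{2m\theta}(1+\eps t)^{-M}$, for any $M$. The region inside these shells contributes at most $\lambda_\eps^{2m}(1+|\omega|)^C$, up to a constant. Summing gives $|S^\eps_{\tau\tau'}(\omega)|\lesssim(1+|\omega|)^C$. This proves \eqref{eq:crit}, and the first claim follows from Theorem~\ref{thm:main}.

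From now on we are in the Gaussian case. After rescaling a shell by $t$, the same bounds give uniform integrability, and the constraint becomes $\sum\omega_i=t^{-1}\omega\to0$. So, as $t\to\infty$, one may replace $\hat K$, $S$ and $\omega$ by $\hat K^h$, $S^h$ and $0$. If $\theta>0$, we sum over $t=\mathrm e^j/\eps$, $j\in\mathbb Z$, by dominated convergence. If $\theta=0$, we take $t=\mathrm e^j$. Before multiplication by $\lambda_\eps^{2m}$, the shells with $t>1/\eps$ add up to $O(1)$, and the average of the others converges to the integral over the unit shell. In both cases $S^\eps_{\tau\tau'}(\omega)\to\Sigma_{\tau\tau'}$. Hence the covariances converge to those of $\eta$.

\smallskip\noindent\emph{Step 2: the critical trees become Gaussian.}
Fix test functions, and set $F_n=\zeta(\psi)+\sum_{\tau\text{ critical}}Y_n\tau(\phi_\tau)$. We show that $F_0$ is asymptotically Gaussian, and we may assume that its limiting variance is positive.

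By Lemma~\ref{lem:wick}, each term of \eqref{eq:flow} for $\dot W_j\tau$ contains either $\xi_j$ or a factor $W_{j+1}\sigma'$ where $\sigma'$ is a chain ending in a noise. This factor is linear in the noise, and is $O(\lambda_\eps)$ for fixed $j$. The other factors are bounded by Proposition~\ref{prop:W}. Hence $\tn{F_0-F_n}\to0$ as $\eps\to0$, for each $n$.

We use the second order Poincar\'e inequality \cite[Thm~1.1]{NPR}. For a polynomial $F$ in a white noise, with variance in a compact subset of $(0,\infty)$, it bounds the Wasserstein distance from $F$ to the Gaussian of the same mean and variance by a constant times
\[
\big(\E\|\delta^2F\|_{\rm op}^4\big)^{1/4}\big(\E\|\delta F\|_{L^2}^4\big)^{1/4}.
\]
It applies here because $\zeta$ is the image of a white noise under a bounded operator on $L^2$. For $F=F_n$, the second factor is $\lesssim\tn{F_n}$, whose upper limit as $\eps\to0$ is bounded uniformly in $n$.

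For the first factor, split each $\phi_\tau$ into $O(2^{nD})$ pieces at scale $2^{-n}$. Then $\delta^2F_n$ is a sum of kernels supported in sets $U\times U$, where the balls $U$ have bounded overlap. Its operator norm is therefore bounded by a constant times the largest of their $L^2$ norms. With $\gamma$ the least degree of a critical tree, Proposition~\ref{prop:W} and Lemma~\ref{lem:norm} give
\[
\E\|\delta^2F_n\|_{\rm op}^4\lesssim2^{nD}2^{-4n(D+\gamma)}.
\]
This tends to $0$ because $\gamma$ is close to $-D/2$. Letting $\eps\to0$ and then $n\to\infty$ proves the claim. Since $\zeta$ is uncorrelated with Wick products, $(\zeta,(\PPi^\eps\tau)_\tau)$ converges to $(\zeta,\eta)$ with $\eta$ independent of $\zeta$. By Theorem~\ref{thm:main} and its proof, $Z^\eps$ and $W$ converge jointly with these fields. We keep the notation $W$ for the limit.

\smallskip\noindent\emph{Step 3: the model of $\eta$.}
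Let $\bar\CS$ be the set of subtrees of the shapes $\sigma/\mathfrak c$, $\sigma\in\CS$. It satisfies Assumption~\ref{ass:generic} for $\alpha$ close to $\alpha_v$. We claim that no product in $\bar\CS$ is low. Restoring any missing noises of collapsed nodes only lowers its degree. The result is a tree $\sigma/\mathfrak c$, where $\sigma\in\CS$ is a product and $\mathfrak c$ has at least two members. Then $\sigma$ has two nodes at which several edges start. By Lemma~\ref{lem:wick} it is not critical, so $\deg\sigma>-D/2$.

Apply Theorem~\ref{thm:main} to $\bar\CS$ with $\zeta=\eta$ and the single block $Q_N^\eps=\varrho^\eps$, where $2^{-N}\asymp\eps$. This yields the BPHZ model $\Pi^\eta$ and a limit $W^\eta$. For both $W$ and $W^\eta$, the limiting blocks $\xi_n$ vanish. So only kernel edges are cut in \eqref{eq:flow}, and $H_{x,n}$ vanishes on noises in \eqref{eq:ident}.

\smallskip\noindent\emph{Step 4: identification.}
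Set $\bar W_n\sigma(\Phi)=\sum_{\mathfrak c}W_n^\eta(\sigma/\mathfrak c)(\Phi_{\mathfrak c})$, where $\Phi_{\mathfrak c}$ is obtained by identifying the variables within each member of $\mathfrak c$. Define $\bar Y$ from $\bar W$ as in \eqref{eq:W}. Choosing a cover of $\sigma$ and then kernel edges of $\sigma/\mathfrak c$ is the same as choosing kernel edges $B$ of $\sigma$ and then a cover of each tree in $\sigma\setminus B$. Hence $\bar W$ satisfies the same identity \eqref{eq:flow} as $W$.

Contraction sends a monomial $w^k$ to zero or to a monomial of the same degree. So $\bar W$ inherits \eqref{eq:mean} from $W^\eta$, as well as \eqref{eq:det} with $\mathrm{err}_J\to0$ in $L^2$. By induction on the number of edges, $W=\bar W$ follows once $Y_0\sigma^k=\bar Y_0\sigma^k$ for $\deg\sigma^k<-D/2$. There are three cases.
\begin{itemize}
\item If $\sigma$ is a noise or has a bare leaf, both sides vanish.
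\item If $\sigma=\CI_a(\sigma')$, both sides are obtained in the same way from $W_0\sigma'=\bar W_0\sigma'$.
\item If $\sigma$ is a product, it is critical and $k=0$. Its only cover is $\{\sigma\}$, so both sides equal $\eta_\sigma$.
\end{itemize}
Finally, insert $W=\bar W$ in \eqref{eq:ident} and use induction on the branches. A root subtree $\sigma$ with no noise in $\partial\sigma$, together with covers of $\sigma$ and of the branches above it, is the same as a cover $\mathfrak c$ of $\tau$ together with a root subtree of $\tau/\mathfrak c$ with no noise in its boundary. The Taylor expansions in $H_{x,n}$ have the same lengths on both sides, since $\mathcal C$ preserves degrees. This gives $\Pi_x\tau=\Pi_x^\eta\mathcal C\tau$.
\end{proof}

\begin{remark}
By \eqref{eq:Sigma}, $\eta_\tau\ne0$ unless $M^h_\tau\prod_iS^h(\omega_i)$ vanishes on $\sum\omega_i=0$, or $\alpha_0=\alpha_v$ and $m>m_*$. If some $\eta_\tau$ is non-zero, no normalisation of larger order than \eqref{eq:lambda} gives a tight family. For the generalised KPZ equation, $\alpha_v=-7/4$ and the critical trees are $\Xi\CI(\Xi)$ and $\CI_{(0,1)}(\Xi)^2$. For $\varphi^4_3$, $\alpha_v=-17/6$ and the critical tree is $\CI(\Xi)^3$. All three give non-zero noises when $S^h>0$ almost everywhere. The borderline normalisations are $|\log\eps|^{-1/4}$ and $|\log\eps|^{-1/6}$ respectively. For a derivative of white noise, \eqref{eq:lambda} gives the factors $\eps^{3/4}$ of \cite{Hai25} and $\eps^{1/2}$ of \cite{GH}.
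\end{remark}

\begin{remark}\label{rem:counter}
For systems, Assumption~\ref{ass:rule} cannot be replaced by subcriticality. On $\R^8$, consider
\[
-\Delta u_1=\xi,\qquad-\Delta u_2=u_1^2,\qquad-\Delta u_3=u_2^2,
\]
with one kernel symbol for each component and a truncated Green's function satisfying $\hat K\ge0$. There are finitely many shapes, so the system is subcritical for every $\alpha$. One has $\alpha_v=-4$, and both $\sigma=\CI(\Xi)^2$ and $\tau=\CI(\sigma)^2$ are critical. Take the Gaussian case with $\alpha_0<-4$ and $S^h>0$, and let $\lambda_\eps=\eps^{\alpha_v-\alpha_0}$. The multipliers in the fourth chaos of $\PPi\tau$ are all non-negative, so
\[
\Var\PPi^\eps\tau(\phi)\gtrsim\iint|\hat\phi(\omega+\omega')|^2\hat K(\omega)^2\hat K(\omega')^2S^\eps_{\sigma\sigma}(\omega)S^\eps_{\sigma\sigma}(\omega')\,d\omega\,d\omega' .
\]
The computation of Step~1 gives $S^\eps_{\sigma\sigma}\to\Sigma_{\sigma\sigma}>0$. Since $\hat K\asymp|\omega|^{-2}$ at infinity, Fatou's lemma shows that the variance diverges for $\phi\neq0$. By the Paley--Zygmund inequality, the models are not tight.
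\end{remark}

\end{document}
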